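# On instability of Martin boundaries of finitely supported random walks on groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Motivated by a threshold phenomenon for jump processes with critical killing, we study how the Martin boundary of a finitely supported random walk depends on the spectral parameter and on the step distribution. In the first part we show that simple random walk on $(\mathbb Z^d*\mathbb Z)\times\mathbb Z$ can have an unstable Martin boundary in the sense of Picardello and Woess. The homeomorphism type of the minimal boundary changes with the spectral parameter, strictly inside the interval of convergence. It also changes with the generating set.

In the second part we construct a finitely supported walk on a hyperbolic group whose Martin boundary at the spectral radius is not the Gromov boundary: two different minimal harmonic functions lie over one boundary point.

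## 1. Introduction

When the Martin boundary of a random walk on a group can be computed, it is usually a geometric object attached to the group. It then survives two natural changes: killing the walk at a constant rate, and replacing one symmetric finitely supported step distribution by another. This paper asks whether that must always be so.

Let $\mu$ be a finitely supported probability measure on a non-amenable group $\Gamma$. We assume that $\mu$ is *admissible*, that is, its support generates $\Gamma$ as a semigroup. Put
$$G_r(x,y)=\sum_{n\ge0}r^n\mu^{*n}(x^{-1}y),\qquad K_r(x,y)=G_r(x,y)/G_r(e,y),$$
and let $R>1$ be the radius of convergence. These functions are finite for $0<r\le R$.

The *Martin boundary* $\mathcal M_r$ is the set of pointwise limits of $K_r(\cdot,y)$ as $y\to\infty$. Its elements are positive and $r$-harmonic, meaning that $h(x)=r\sum_s\mu(s)h(xs)$. The group acts on $\mathcal M_r$ by translation followed by normalization at $e$.

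We use two standard facts, see [W, §24]. The normalized minimal $r$-harmonic functions form a subset $\mathcal M_r^{\min}$ of $\mathcal M_r$, and every positive $r$-harmonic function $h$ is an integral of them. The $h$-transformed walk converges almost surely to a point of $\mathcal M_r^{\min}$.

Picardello and Woess [PW] introduced the notion of a *stable* Martin boundary. It includes the following two requirements.

**(S1)** For $r,r'\in(0,R)$, the identity of $\Gamma$ extends to a homeomorphism $\Gamma\cup\mathcal M_r\to\Gamma\cup\mathcal M_{r'}$.

**(S2)** For $r\in(0,R)$, it extends to a continuous map $\Gamma\cup\mathcal M_r\to\Gamma\cup\mathcal M_R$.

If $\Gamma$ is hyperbolic and $r<R$, then $\Gamma\cup\mathcal M_r$ is the Gromov compactification $\Gamma\cup\partial\Gamma$, by Ancona's theorem ([A], or [G2, Theorem 1.2]). For symmetric $\mu$ this remains true at $r=R$ [GL, G1]. Dussaule and Gekhtman [DG] proved stability for symmetric walks on groups that are hyperbolic relative to virtually abelian subgroups.

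In the other direction, Ignatiouk-Robert [I] found unstable reflected walks on a half-space, and Gouëzel [G2] found pathological Martin boundaries for measures with infinite support. To our knowledge, no finitely supported walk on a group was known to violate **(S1)** or **(S2)**. The goal of this paper is to show that both can fail.

Let $\Gamma_d=(\mathbb Z^d*\langle b\rangle)\times\mathbb Z$, and let $\mu_m$ be the uniform measure on the symmetric generating set
$$\{(\pm e_i,0):1\le i\le d\}\cup\{(b^{\pm1},j):|j|\le m\}.$$
Call two Martin boundaries of $\Gamma_d$ *essentially different* if there is no equivariant homeomorphism between them, and there is no homeomorphism at all between their minimal parts.

**Theorem 1.1 (Instability below the spectral radius).** *Let $d$ be sufficiently large.*

*(a) There are $0<r_1<r_2<1$ such that, for $\mu_1$, the boundaries $\mathcal M_r$ and $\mathcal M_{r'}$ are essentially different whenever $r\le r_1$ and $r_2\le r'\le1$. In particular, **(S1)** fails.*

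*(b) For all large $m$, the ordinary Martin boundaries $(r=1)$ of $\mu_1$ and $\mu_m$ are essentially different.*

Thus the Martin boundary of a Cayley graph can depend on the generating set. We do not determine whether the full boundaries in Theorem 1.1 are homeomorphic when the group action is ignored.

On a hyperbolic group **(S1)** always holds, and only $r=R$ is in question. Gouëzel proved that $\mathcal M_R=\partial\Gamma$ without symmetry for free and surface groups, and expected this for all hyperbolic groups. See [G1, §1], the remark after [G2, Theorem 1.3], and the earlier conjecture in [GL, §1]. Our second result gives a negative answer.

**Theorem 1.2 (Instability at the spectral radius).** *There exist a torsion-free non-elementary hyperbolic group $\Gamma$, an admissible finitely supported probability measure on $\Gamma$, and two sequences converging to the same point of $\partial\Gamma$, along which $K_R$ converges to two different minimal $R$-harmonic functions. In particular, $\Gamma\cup\mathcal M_R$ is not the Gromov compactification, and **(S2)** fails.*

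Our question is motivated in part by work of Kim, Song and Vondraček [KSV]. They consider jump processes in a half-space with kernels degenerating at the boundary, killed at the rate $cx_d^{-\alpha}$. The constant $c$ selects the exponent $p$ for which $x_d^p$ is harmonic. For suitable kernels the boundary Harnack principle holds when $p$ is small and fails when $p$ passes a threshold, because travel along the boundary becomes cheaper than travel through the interior. So the strength of the killing alone can change the boundary theory.

In our first part the character $e^{kz}$ of the centre is analogous to $x_d^p$. The killing selects the extreme value of $k$, and this moves an auxiliary walk across the threshold found by Cartwright [C] on free products. The collapse of a sphere at that threshold appears, at $r=R$, in [DG].

In the second part there is a similar cheap route along the boundary. A finitely supported walk has no long jumps, but we build them from an exponentially distorted free subgroup. The weights are tuned so that one aperiodic family of distorted words is exactly critical. This tuning is inspired by aperiodic optimizers [BM] and by quasi-periodic localization [FSW]. No theorem of [KSV], [BM] or [FSW] is used.

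The paper is organized as follows. Section 2 describes the minimal harmonic functions on $\Gamma_d$, and Section 3 proves Theorem 1.1. Sections 4–7 are independent of the first part and have their own notation. Section 4 constructs the hyperbolic group, Section 5 estimates weights along positive words, and Section 6 proves Theorem 1.2. The proof of the main estimate, Lemma 5.3, is postponed to Section 7.

Constants $c,c_1,c_2,\dots$ are positive, and their labeling is local to each proof or subsection. The notation $f\asymp g$ means that $f/g$ is bounded above and below by positive constants.

## 2. Minimal harmonic functions on $\Gamma_d$

In this section and the next, $d\ge5$, $m\ge1$, $0<r\le1$, $A=\mathbb Z^d$ and $H=A*\langle b\rangle$. Let $\sigma$ be the simple random walk measure on $A$, and put
$$x=\frac{rd}{d+2m+1},\qquad Y(s)=\frac r{d+2m+1}\sum_{|j|\le m}s^j,\qquad \nu_Y=x\sigma+\frac Y2(\delta_b+\delta_{b^{-1}}).$$
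The function $e^{kz}\varphi(g)$ is $r$-harmonic on $\Gamma_d$ if and only if $\varphi$ is $\nu_{Y(e^k)}$-harmonic on $H$.

Let $G^Y$ and $F^Y$ be the Green and first passage functions of $\nu_Y$. Then $G_r(e,(g,z))$ is the coefficient of $s^z$ in $G^{Y(s)}(e,g)$. Let $Y_c$ be the radius of convergence of $G^Y(e,e)$ as a series in $Y$. Since $H$ is non-amenable, Kesten's theorem gives $Y(1)<Y_c$. Define $k^*>0$ by $Y(e^{k^*})=Y_c$.

We call the cosets of $A$ *flats*. The flats and the $b$-edges of the Cayley graph of $H$ form a tree. Put $f=F^Y(e,b)$ and $w=Yf$, so that $w$ is the weight of the excursions that start with $b^{\pm1}$. The walk induced on $A$ has weight $x\sigma+w\delta_0$, and its Green function is
$$\mathsf g_w(a)=\sum_{n\ge0}x^n\sigma^{*n}(a)(1-w)^{-n-1}.$$
This is finite exactly when $w\le1-x$. For $g=a_0b^{\pm1}a_1\cdots b^{\pm1}a_L$ without cancellation, decomposition at cut points gives
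$$G^Y(e,g)=\mathsf g_w(0)\,f^L\prod_{i=0}^L\frac{\mathsf g_w(a_i)}{\mathsf g_w(0)}.\tag{2.1}$$
Deleting the edge from $e$ to $b$ changes the Green function at $e$ to $(\mathsf g_w(0)^{-1}+w/2)^{-1}$, and $f$ is $Y/2$ times this number. Hence
$$Y^2=\Psi(w):=w^2+2w/\mathsf g_w(0).\tag{2.2}$$
In particular $f<1$. These are the usual free product identities, see [W, §9].

By monotone convergence, $w_c:=w(Y_c)\le1-x$ and $G^{Y_c}$ is finite. Let $U=d^{-1}\sum_i\cos\vartheta_i$ with independent uniform angles $\vartheta_i$, and let $B_i(d)=\mathbb E(1-U)^{-i}$ for $i=1,2$. These are finite, and $B_2(d)\le B_2(5)$ by Jensen's inequality.

**Lemma 2.1.** *(a) If $w_c<1-x$, then $\Psi'(w_c)=0$.*

*(b) If $(1-x)B_2(5)<x^2$, then $w_c=1-x$.*

*(c) There is $x_0(d)>0$ such that $w_c<1-x$ for $x\le x_0(d)$.*

**Proof.** Differentiating (2.2) shows that $\Psi'>0$ on $[0,w_c)$. If $w_c<1-x$ and $\Psi'(w_c)>0$, then $w(Y)$ and $G^Y(e,e)$ extend analytically through $Y_c$. This contradicts Pringsheim's theorem and proves (a).

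Write $\mathsf g=\mathsf g_w(0)=\mathbb E(1-w-xU)^{-1}$. Then
$$\Psi'=2w+2(\mathsf g-w\mathsf g')/\mathsf g^2,\qquad \mathsf g\ge1,\qquad \mathsf g'\le B_2(d)/x^2 .$$
Under the assumption of (b), $\Psi'>0$ on $[0,1-x]$, so (b) follows from (a). Finally,
$$\tfrac12\Psi'(1-x)=x/B_1-(1-x)(B_2/B_1^2-1).$$
Since $B_2>B_1^2$, this is negative for small $x$, which gives (c). □

Suppose that $|k|\le k^*$, $Y=Y(e^k)$, and that $\theta\in\mathbb R^d$ satisfies
$$\frac xd\sum_i\cosh\theta_i+w(Y)=1.\tag{2.3}$$
Define $h_{\theta,k}(g,z)=e^{kz+\theta\cdot a}F^Y(g,a)$, where $a$ is the point of $A$ closest to $g$. This function is $r$-harmonic. Let $E$ be the set of all $h_{\theta,k}$. It is homeomorphic to the solution set of (2.3), and therefore
$$E\cong S^d\ \text{ if }w_c=1-x,\qquad E\cong S^{d-1}\times[-1,1]\ \text{ if }w_c<1-x.\tag{2.4}$$

We record two facts about a positive $\nu_Y$-harmonic function $\varphi$. First, $\varphi(g)\ge F^Y(g,g')\varphi(g')$. So $\varphi|_A$ is superharmonic for $x\sigma+w\delta_0$, which forces $w\le1-x$ and $Y\le Y_c$.

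Second, suppose that
$$\varphi(ab^{\pm1})=f\varphi(a)\qquad\text{for all }a\in A.\tag{2.5}$$
On a branch hanging from $a$, the function $\varphi-F^Y(\cdot,a)\varphi(a)$ is non-negative and harmonic, and it vanishes at the root. So it vanishes on the branch. Thus the solutions of (2.5) correspond linearly to the positive harmonic functions of $x\sigma+w\delta_0$ on $A$.

**Lemma 2.2.** *We have $E\subset\mathcal M_r^{\min}$. Every connected subset of $\mathcal M_r^{\min}$ either lies in a translate of $E$ or admits a continuous injection into $\mathbb R$.*

**Proof.** Let $h$ be minimal. Its translate by a central element is harmonic and at most $ch$, so it is proportional to $h$. Hence $h=e^{kz}\varphi(g)$, where $\varphi$ is minimal for $\nu_Y$ and $Y=Y(e^k)$.

Write $\varphi=\lim G^Y(\cdot,g_n)/G^Y(e,g_n)$. Along a subsequence, the points $g_n$ eventually lie on one side of any given $b$-edge. Orient the edge, from $v'$ to $v$, towards that side. Then $\varphi(v')=f\varphi(v)$. Since $f<1$, the orientations are determined by $h$ and are constant on connected sets. They lead to an end of the tree or to a flat.

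In the first case, $\varphi(g)=F^Y(g,v)/F^Y(e,v)$ for $v$ far along the ray. So $h$ is determined by the end and by $k$. In the second case we translate the flat to $A$. Then (2.5) holds, so $\varphi|_A$ is minimal. It is therefore an exponential, and $h\in E$.

Finally, write $h_{\theta,k}$ as an integral of minimal functions $e^{k'z}\varphi'$. Uniqueness of Laplace transforms gives $k'=k$ almost everywhere. Each $\varphi'$ satisfies (2.5) with "$\ge$", and the integral satisfies it with equality. So almost every component lies in $E$. A second use of Laplace transforms shows that almost every component equals $h_{\theta,k}$. □

## 3. Proof of Theorem 1.1

Let $\mathrm{Fix}$ be the set of points of $\mathcal M_r$ fixed by $A\times\mathbb Z$. It contains $E$.

**Lemma 3.1.** *If $w_c<1-x$, then $\mathrm{Fix}\setminus E$ is countable.*

**Proof.** *Step 1: Coefficient asymptotics.* By Lemma 2.1(a) and (2.2), there is $l\ge2$ such that, near $Y_c$, the function $w$ is analytic in $(Y_c-Y)^{1/l}$ with non-zero linear term. Each of $f=w/Y$, $(1-w)^{-1}$ and (2.1) is analytic in $(w,Y)$ near $(w_c,Y_c)$, with positive $w$-derivative. Here we use that $\mathsf g_w(a)/\mathsf g_w(0)$ is a power series in $x/(1-w)$ with non-negative coefficients.

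On the circle $|s|=e^{k^*}$ we have $|Y(s)|<Y_c$ except at $s=e^{k^*}$, where $Y'>0$. By singularity analysis [FS, Chapter VI] and the symmetry $s\to1/s$, the coefficient of $s^j$ in each of these functions is asymptotic to a positive multiple of
$$\upsilon(j)=(1+|j|)^{-1-1/l}e^{-k^*|j|}.$$
Consequently $K_r(\cdot,(g,z))$ converges as $z\to\pm\infty$ for each fixed $g$. These limits form a countable set.

The coefficients $f_j$ of $f$, and those of $(1-w)^{-1}$, are all positive, hence comparable to $\upsilon(j)$. One of two integers with sum $i$ has modulus at least $|i|/2$. This gives $\upsilon*\upsilon\asymp\upsilon$ and
$$\sum_{j+j'=i,\ |j|,|j'|>M}\upsilon(j)\upsilon(j')\le\epsilon_M\upsilon(i),\qquad\text{where }\epsilon_M\to0\text{ as }M\to\infty.\tag{3.1}$$

*Step 2: Tightness.* Let $g\ne e$ have word length $|g|$, and put $Q(z)=G_r(e,(g,z))$. The series for $\mathsf g_w(a)/\mathsf g_w(0)$ starts at the power $|a|$. So by (2.1), $Q=u^{*L}*Q'$ with $Q'\ge0$ and $L\ge|g|/2$, where $u$ is the coefficient sequence of $f$ or of $(1-w)^{-1}$.

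Give $(Z_0,\dots,Z_L)\in\mathbb Z^{L+1}$ the law proportional to $Q'(z-\sum Z_i)\prod u(Z_i)$. This law is exchangeable. Conditioning on $Z_0+Z_1$ and using (3.1), we get $\mathbb P(|Z_0|>M,|Z_1|>M)\le c\epsilon_M$. Apply the Cauchy–Schwarz inequality to the number of indices with $|Z_i|>M$. This gives $\mathbb P(|Z_0|>M)^2\le c\epsilon_M+1/L$. Since $u*Q\le cQ$,
$$\sum_{|j|>M}f_jQ(z-j)\le c(\epsilon_M+1/|g|)^{1/2}Q(z).\tag{3.2}$$

*Step 3.* Let $h=\lim K_r(\cdot,y_n)\in\mathrm{Fix}$, where $y_n=(g_n,z_n)$. By Step 1 we may assume that $g_n\to\infty$. Since $h$ is fixed, $h=e^{kz}\varphi(g)$ with $\varphi(ag)=e^{\theta\cdot a}\varphi(g)$ for $a\in A$.

After passing to a subsequence, there is $a\in A$ that is not the closest point of $A$ to any $g_n$. Then
$$G_r((ab^{\pm1},0),y_n)=\sum_jf_j\,G_r((a,j),y_n).$$
By (3.2) we may divide by $G_r(e,y_n)$ and pass to the limit. We obtain $\varphi(ab^{\pm1})=f(Y(e^k))\varphi(a)$. Translating by $A$ gives (2.5), so $h\in E$. □

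**Proof of Theorem 1.1.** If $w_c=1-x$, then both $\mathcal M_r^{\min}$ and $\mathrm{Fix}$ contain a topological $d$-sphere, by (2.4) and Lemma 2.2.

If $w_c<1-x$, then neither does. Indeed, $S^d$ admits no continuous injection into $\mathbb R^d$, while $E$ embeds in $\mathbb R^d$. For $\mathcal M_r^{\min}$ the claim now follows from Lemma 2.2. A sphere in $\mathrm{Fix}$ would meet the complement of the compact set $E$ in a countable, relatively open set, by Lemma 3.1. That set would be empty, which is impossible.

Thus the two cases give essentially different boundaries. For $m=1$ and large $d$, Lemma 2.1(b) applies for all $r$ close to $1$, since $x=rd/(d+3)$. Lemma 2.1(c) applies when $r$ is small, and also when $r=1$ and $m$ is large. Finally, a homeomorphism as in **(S1)** would be equivariant. □

## 4. A hyperbolic group

Let $F$ be the free group on $a,b$. Let $F^+$ be the set of positive words, including the empty word $e$, and let $|w|$ be the length of $w\in F^+$. On $\mathbb R^2$ we use the maximum norm.

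Given positive words $\phi_i(x)$, for $i\in\{0,1\}$ and $x\in\{a,b\}$, let $A_i$ be the matrix whose row $x$ counts the letters $a$ and $b$ in $\phi_i(x)$. Let $n_i(x)$ be the number of occurrences of $ab$ in $\phi_i(x)$.

**Lemma 4.1.** *There are $\lambda\ge1000$ and four positive words $\phi_i(x)$ of length $\lambda$ such that:*

*(a) $\phi_i(x)$ begins and ends with $x$;*

*(b) no word of length at least $\lambda/20$ occurs twice among them;*

*(c) $\|A_i^{-1}\|\le8/\lambda$, and $P_i:=-A_i^{-1}n_i$ satisfies $\|P_i\|\le1/2$ and $A_{1-i}P_i+n_{1-i}\le-\lambda/15$ in each coordinate.*

**Proof.** Choose all letters independently. In $\phi_0(a),\phi_0(b),\phi_1(a),\phi_1(b)$ let the probability $p$ of the letter $a$ be $\frac15,\frac25,\frac35,\frac45$, respectively. Then overwrite the end letters to get (a). Two given occurrences of length $l$, overlapping or not, agree with probability at most $c(4/5)^l$. So (b) holds with probability tending to one as $\lambda\to\infty$.

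The rows of $A_i/\lambda$ tend to $(p,1-p)$, and $n_i(x)/\lambda\to p(1-p)$. Both limit matrices have inverses of norm $7$. Moreover $P_0\to-\frac1{25}(12,2)$ and $P_1\to-\frac1{25}(2,12)$. For these limits, $pP_i(a)+(1-p)P_i(b)+p(1-p)$ equals $-(p-\frac15)(p-\frac25)$ if $i=0$, and $-(p-\frac35)(p-\frac45)$ if $i=1$. At the other two values of $p$ this is at most $-2/25$, which gives (c). □

Fix such words. By (a), each $\phi_i$ extends to an endomorphism of $F$ that sends reduced words to reduced words. So $F$ embeds in the multiple HNN extension
$$\Gamma=\langle a,b,t_0,t_1\mid t_ixt_i^{-1}=\phi_i(x),\ \ i\in\{0,1\},\ x\in\{a,b\}\rangle .$$
A subword of a relator of length at least $\lambda/6$ contains at least $\lambda/20$ consecutive letters of some $\phi_i(x)^{\pm1}$. By (b), the presentation satisfies $C'(1/6)$, and no relator is a proper power. Hence $\Gamma$ is torsion-free and hyperbolic (see [LS, Chapter V]). It maps onto the free group on $t_0,t_1$, so it is non-elementary.

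The *height* of an element is its total exponent sum in $t_0,t_1$. The group acts on $\mathbb R$, with $a,b$ acting by $y\mapsto y+1$ and $t_i$ by $y\mapsto\lambda y$. Thus a letter $a$ or $b$ read at height $h$ contributes $\lambda^h$ to the translation part.

For $\sigma\in\{0,1\}^j$ put $\phi_\sigma=\phi_{\sigma_1}\circ\dots\circ\phi_{\sigma_j}$ and $t_\sigma=t_{\sigma_1}\cdots t_{\sigma_j}$. Then $\phi_\sigma(x)=t_\sigma xt_\sigma^{-1}$.

Let $\omega_l=1$ if $l\in\{1,2,4,8,\dots\}$, and $\omega_l=0$ otherwise. The distance between consecutive ones determines their position. Therefore
$$\omega_{p+1}\cdots\omega_{p+l}\ \text{ occurs only once in }\omega\ \text{ if }l\ge4(p+1).\tag{4.1}$$
Put $\Phi_j=\phi_{\omega_1\cdots\omega_j}$ and $y_j=t_{\omega_1}\cdots t_{\omega_j}$.

A word representing $\Phi_j(x)$ with maximal height $h$ has at least $2h+\lceil\lambda^{j-h}\rceil\ge2j+1$ letters. So the word $y_jxy_j^{-1}$ is geodesic. Hence
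$$\Phi_j(a)\ \text{ and }\ \Phi_j(b)\ \text{ both converge to }\ \lim_jy_j\in\partial\Gamma.\tag{4.2}$$

## 5. Estimates along positive words

Let $\theta\in[-\lambda,\lambda]^2$ and $\varepsilon>0$. The *heavy steps* $a$, $b$, $ab$ receive the weights $e^{\theta_a}$, $e^{\theta_b}$, $e^{\lambda+\theta_a+\theta_b}$. The *light steps* $a^{-1},b^{-1},t_0^{\pm1},t_1^{\pm1}$ each receive the weight $\varepsilon$.

A *path* $\gamma$ is a finite sequence of steps. We write $\ell(\gamma)$ for the number of its steps, $\pi(\gamma)$ for the product of their weights, and $\bar\gamma\in\Gamma$ for their product, the *displacement*. A path *visits* its partial products.

Two constants $M\ge2\lambda$ and $\beta\ge1$ will be chosen in Section 7. Let $\mathcal U$ be the set of subwords of the words $\Phi_j(z)$, where $j\ge0$, $z\in F^+$ and $|z|\le M$.

For $u\in\mathcal U$ put $u_0=u$. As long as $|u_{h-1}|>M$, write $u_{h-1}=p_h\phi_{\omega_h}(u_h)q_h$ with $|p_h|,|q_h|<\lambda$, using the decomposition inherited from a fixed word $\Phi_j(z)$ containing $u$. The process stops at some $k=k(u)$ with $|u_k|\le M$. We have $|u|\le(M+2)\lambda^k$, and $|u|>2\lambda^k$ if $k\ge1$. In $\Gamma$,
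$$u=p_1t_{\omega_1}\cdots p_kt_{\omega_k}\,u_k\,t_{\omega_k}^{-1}q_k\cdots t_{\omega_1}^{-1}q_1 .\tag{5.1}$$

An *atom* is a non-empty path with displacement in $\mathcal U$ that is not a concatenation of two non-empty paths with displacements in $F^+$. Every path with displacement in $\mathcal U$ is a concatenation of atoms. Atoms other than the three heavy steps are called *light*. A light atom has at least two steps, and one of them is light.

Fix $n\in\{2,3,\dots,\infty\}$ and consider only atoms with at most $n$ steps. For $w\in F^+$ let $\mathcal R(w)$ be the set of paths with displacement $w$ that are concatenations of such atoms. The empty path belongs to $\mathcal R(e)$. Put $Z(w)=\sum_{\gamma\in\mathcal R(w)}\pi(\gamma)$. We introduce the condition

**(H)** $\displaystyle\quad\Xi:=\sum_{\alpha\text{ light}}\ell(\alpha)(1+|\bar\alpha|)^{4\lambda^2+\beta+1}\pi(\alpha)\le\eta:=\tfrac18(2e^\lambda)^{-M}.$

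In a product of atoms with displacement $w$, at most $|w|$ factors have non-trivial displacement, and the others are light. Summing a geometric series, we see that **(H)** implies
$$Z(e)\le2,\qquad e^{\theta_x}\le Z(x)\le2e^{\theta_x},\qquad\sum_{\gamma\in\mathcal R(w)}(1+\ell(\gamma))\pi(\gamma)\le C(w),\tag{5.2}$$
where $C(w)$ does not depend on $n$, $\theta$ or $\varepsilon$.

For non-empty $w,w'$, let $J(w,w')=\lambda$ if $w$ ends with $a$ and $w'$ begins with $b$. Otherwise let $J(w,w')=0$.

**Lemma 5.1.** *Assume **(H)**, and assume that $Z(\Phi_i(x))\ge e^{-\lambda}$ for all $i\le j$ and $x\in\{a,b\}$. Then the following hold for positive words with $|ww'|\le\lambda^{j+1}$.*

*(a) $Z(w)Z(w')\le2Z(ww')$.*

*(b) Fix a letter position in $w$ and $L\ge1$. Consider the paths in $\mathcal R(w)$ having a factorization in which a light atom with $|\bar\alpha|\ge L$ covers that position. Their total weight is at most $\frac12L^{-\beta}Z(w)$.*

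*(c) $|\log Z(ww')-\log Z(w)-\log Z(w')-J(w,w')|\le5$ if $w,w'\ne e$.*

**Proof.** We prove (a) by induction on $|ww'|$. The case $w'=e$ follows from (5.2). Suppose that (a) holds up to total length $l\le\lambda^{j+1}$.

A word $u\in\mathcal U$ with $|u|\le l$ is a product of at most $2\lambda k(u)+M$ words $\Phi_i(x)$ with $i\le k(u)\le j$. Hence $Z(u)\ge(2e^\lambda)^{-M}(1+|u|)^{-4\lambda^2}$, and **(H)** gives
$$\sum_{\alpha\text{ light},\ |\bar\alpha|\le l}\ell(\alpha)(1+|\bar\alpha|)^{\beta+1}\frac{\pi(\alpha)}{Z(\bar\alpha)}\le\frac18 .\tag{5.3}$$
Let $|w|\le l$ and $w=w_1\bar\alpha w_2$. The paths that use $\alpha$ at this position have weight at most
$$Z(w_1)\pi(\alpha)Z(w_2)\le4\pi(\alpha)Z(w)/Z(\bar\alpha).\tag{5.4}$$

If a path in $\mathcal R(w)$ visits $w$ before its end, then one of its light atoms $\alpha$ visits $w$ before its own end. For given $\alpha$ this leaves at most $\ell(\alpha)$ positions. By (5.3) and (5.4), the paths that visit $w$ only at the end have weight at least $Z(w)/2$. Concatenation of these paths with paths in $\mathcal R(w')$ is injective. This proves (a) for total length $l+1$.

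Part (b) follows from (5.3) and (5.4), since $\alpha$ can cover a given letter in at most $|\bar\alpha|$ positions.

For (c), a path in $\mathcal R(ww')$ either splits at the junction, or crosses it by a step $ab$, or crosses it by a light atom. By (b) the last case has weight at most $Z(ww')/2$. If $w=w_1a$ and $w'=bw_2$, the second case has weight at most $Z(w_1)\pi(ab)Z(w_2)\le e^\lambda Z(w)Z(w')$. Thus
$$Z(ww')\le4e^{J(w,w')}Z(w)Z(w').$$
When $J=0$, the lower bound is (a). When $J=\lambda$, the bound just proved and (5.2) give $Z(w)\le8Z(w_1)e^{\theta_a}$ and $Z(w')\le8e^{\theta_b}Z(w_2)$. So by (a),
$$Z(ww')\ge\tfrac12Z(w_1)\pi(ab)Z(w_2)\ge e^\lambda Z(w)Z(w')/128 .$$
This proves (c), since $\log128<5$. □

Put $e_j=(\log Z(\Phi_j(x)))_{x=a,b}\in\mathbb R^2$. We say that the weights are *tuned* if

**(T)** $\quad\|e_j-\lambda P_{\omega_{j+1}}\|\le48$ for all $j\ge0$.

Then $\|e_j\|\le\lambda$. So under **(H)** and **(T)**, Lemma 5.1 holds for words of all lengths.

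**Lemma 5.2.** *Assume **(H)** and **(T)**. If $\sigma\in\{0,1\}^i$ first differs from $\omega$ at index $l$, then $\log Z(\phi_\sigma(x))\le-\lambda^{i-l}$.*

**Proof.** Let $i=l$ first. The word $\Phi_{l-1}(y)$ begins and ends with $y$. So Lemmas 5.1(c) and 4.1(c) give
$$\log Z(\phi_\sigma(x))\le(A_{\sigma_l}e_{l-1}+\lambda n_{\sigma_l})(x)+5\lambda\le-\lambda^2/15+53\lambda\le-2\lambda .$$
In general $\phi_\sigma(x)$ is a product of $\lambda^{i-l}$ such words, and each junction adds at most $\lambda+5$. □

The next lemma is the main estimate of the second part. It is proved in Section 7.

**Lemma 5.3.** *There are $M$, $\beta$ and $\varepsilon_0>0$ such that, for all finite $n$, all $\theta\in[-\lambda,\lambda]^2$ and all $\varepsilon\le\varepsilon_0$, conditions **(H)** and **(T)** imply $\Xi\le\eta/2$.*

## 6. Proof of Theorem 1.2

*Step 1: Tuning for finite $n$.* For each $\theta$, the sum $\Xi$ is a non-zero polynomial in $\varepsilon$ with non-negative coefficients and no constant term. Let $\varepsilon(\theta)$ be the largest $\varepsilon\le\varepsilon_0$ for which **(H)** holds. It is positive and continuous in $\theta$. We use these weights. By (5.2), each $e_j$ is continuous in $\theta$.

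Put
$$r_j=e_{j+1}-A_{\omega_{j+1}}e_j-\lambda n_{\omega_{j+1}},$$
and let $\tilde r_j$ be $r_j$ with its coordinates truncated to $[-5\lambda,5\lambda]$. Since $\|A_i^{-1}\|\le8/\lambda$, the equations
$$f_j=\lambda P_{\omega_{j+1}}+A_{\omega_{j+1}}^{-1}(f_{j+1}-\tilde r_j),\qquad j\ge0,$$
have a unique bounded solution, and $f_0$ is continuous in $\theta$. This solution satisfies $\|f_j\|\le\lambda-1$ and $\|f_j-\lambda P_{\omega_{j+1}}\|\le48$.

By (5.2), $\|e_0-\theta\|\le\log2$. So $\theta\mapsto f_0-e_0+\theta$ maps $[-\lambda,\lambda]^2$ into itself. By Brouwer's theorem there is $\theta^{(n)}$ with $e_0=f_0$.

Suppose that $e_i=f_i$ for $i\le j$. Then Lemma 5.1(c) gives $\|r_j\|\le5\lambda$. Hence $\tilde r_j=r_j$ and $e_{j+1}=f_{j+1}$. Thus **(T)** holds at $\theta^{(n)}$. Lemma 5.3 now gives $\Xi\le\eta/2$, and by maximality $\varepsilon(\theta^{(n)})=\varepsilon_0$.

*Step 2: Passage to the limit.* Let $\theta$ be a limit point of $(\theta^{(n)})$, and take $\varepsilon=\varepsilon_0$ and $n=\infty$. Condition **(H)** holds by Fatou's lemma. By the last bound in (5.2), each $Z(w)$ converges along the subsequence, so **(T)** holds too.

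Let $r$ be the total weight of the nine steps, and let $\mu$ be the weight divided by $r$. This measure is admissible. For $u\in\mathcal U$ we now have $Z(u)=G_r(e,u)$. In particular $G_r(e,e)\le2$, and so $r\le R$.

*Step 3: Two disjoint limit sets.* Let $\mathcal L_x\subset\mathcal M_r$ be the set of limit points of $K_r(\cdot,\Phi_m(x))$ as $m\to\infty$. For $j<m$, the word $\Phi_j(x)$ is a prefix of $\Phi_m(x)$. So Lemma 5.1(c) gives
$$G_r(e,\Phi_j(x))\,h(\Phi_j(x))\ge e^{-\lambda-5},\qquad h\in\mathcal L_x,\ j\ge0.\tag{6.1}$$

Let $x'$ be the other letter, and let $w=\Phi_m(x)$. The point $\Phi_j(x')$ is not a prefix of $w$. So a path from $e$ to $w$ can visit it only within a light atom $\alpha$, starting at some prefix $w_1$. The reduced word $w_1^{-1}\Phi_j(x')$ determines both $w_1$ and $j$. Hence each $\alpha$ admits at most $\ell(\alpha)$ pairs $(w_1,j)$.

By (5.3) and (5.4), the weights of the paths visiting $\Phi_j(x')$ have sum over $j$ at most $Z(w)/2$. The paths visiting a point $v$ have weight $G_r(e,v)G_r(v,w)/G_r(e,e)$. Therefore
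$$\sum_{j\ge0}G_r(e,\Phi_j(x'))\,h(\Phi_j(x'))\le1,\qquad h\in\mathcal L_x.\tag{6.2}$$
By (6.1) and (6.2), $\mathcal L_a\cap\mathcal L_b=\emptyset$.

*Step 4: Conclusion.* Let $h\in\mathcal L_x$. By (6.1), the $h$-transformed walk visits each $\Phi_j(x)$ with probability at least $e^{-\lambda-5}/2$. So with positive probability it visits infinitely many of these points. It converges almost surely to a minimal point, and hence $\mathcal L_x$ contains a minimal function.

By (4.2) and Step 3, we have two sequences with the same limit in $\partial\Gamma$ and different minimal limits in $\mathcal M_r$. Ancona's theorem excludes this when $r<R$. Hence $r=R$, and the same theorem shows that **(S2)** fails. □

## 7. Proof of Lemma 5.3

Throughout this section $n$ is finite and **(H)** and **(T)** hold. No constant depends on $n$, $\theta$ or $\varepsilon$. The plan is to expose as few light steps of an atom as possible. We then show that each exposed step, which costs a factor $\varepsilon$, brings only a bounded gain in weight and in the number of choices.

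### 7.1. Schemes

Let $\alpha$ be a light atom, $u=\bar\alpha$, $k=k(u)$, and let $0<\tau<\ell(\alpha)$ be an integer. The word $u$ traces a segment $[e,u]$ in the Cayley graph for the generators $a,b,t_0,t_1$. Call its edges, other than the first and the last, *protected*.

Choose some light steps of $\alpha$, to be called *exposed*. Remove them, and cut $\alpha$ also at time $\tau$. The choice is *allowed* if each resulting piece belongs to some $\mathcal R(w)$, and the segment labelled $w$ from the starting point of that piece contains no protected edge.

Exposing all light steps is allowed, since $\alpha$ visits no interior vertex of $[e,u]$. Fix an allowed choice with the least number $s$ of exposed steps. Since $\alpha$ is an atom, $s\ge1$.

List the exposed steps and the displacements of the pieces in order, with a mark $*$ at the times $0$, $\tau$ and $\ell(\alpha)$. Append the inverse of the right side of (5.1), which we call the *closing word*. The result is a *scheme*
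$$\mathbf s=h_1w_1\cdots h_Sw_S,\qquad S\le s+3+2\lambda k+M .$$
Each $h_l$ is a light letter or a mark. The positive words $w_l$ are the *runs*, and they are empty within the closing word. With the marks omitted, $\mathbf s$ is trivial in $\Gamma$.

The pair $(\alpha,\tau)$ is determined by $\mathbf s$ and the pieces $\gamma_l\in\mathcal R(w_l)$, and $\pi(\alpha)=\varepsilon^s\prod\pi(\gamma_l)$. Let $\mathrm{wt}(\mathbf s)$ be the sum of $\prod\pi(\gamma_l)$ over the pairs $(\alpha,\tau)$ with scheme $\mathbf s$.

### 7.2. Diagrams

For each scheme fix a van Kampen diagram of least area [LS, Chapter V], with the boundary read counterclockwise. Each cell has a *top* edge $x$, a *bottom* $\phi_i(x)$ and two $t_i$-edges. Cells glued along $t$-edges form the usual corridors, which we call *rows*. A $t$-edge lying on no cell counts as an empty row.

By minimality the top of a row has a reduced label, and hence so does its bottom. No row closes up, because $F$ embeds in $\Gamma$. So the rows pair the $t$-letters of $\mathbf s$, and there are at most $S$ of them.

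Removing the rows leaves a disjoint union of trees. With the rows as edges, these trees are the vertices of a *dual tree*. Going around one of them we read its *sides*: tops and bottoms of rows, runs, and single letters $a^{-1},b^{-1}$ of the boundary. There are at most $2S$ sides in all. Each side is a geodesic segment in its tree, so two sides meet in a segment or not at all. We use the following elementary fact.

$(*)$ In the convex hull of $q$ segments of a tree, there are at most $8q$ pairs consisting of a vertex and an incident edge, where the vertex is a branch point or an endpoint of one of the segments.

Orient each edge by its positive letter. Each of its two banks belongs to one side, and runs occupy right banks. A cell is *direct* if it occupies the right bank of its top edge, and *reverse* otherwise.

A cell is *regular* if its bottom lies along a single run or along the top of a single row. In the latter case the $\lambda$ cells beneath it are its *children*.

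The bottom of a cell cannot lie along the bottom of another row. Otherwise two cells would share at least $\lambda/2$ consecutive bottom edges, and by Lemma 4.1(b) they would cancel. So the bottom of an irregular cell passes through a branch point or an endpoint of a side. By $(*)$, there are $O(S)$ irregular cells.

A regular reverse cell cannot lie along a run, so it has $\lambda$ reverse children. Each cell has at most one parent. Hence there are $O(S)$ reverse cells.

We define *slabs* recursively. A run is a slab of depth $0$, and its members are its letters. Given a slab of depth $i$ and a row, take the cells of the row whose bottoms lie along the tops of the members of that slab. If there are any, they form a slab of depth $i+1$.

A slab is an interval of direct cells in its row. It is determined by its row and its run, since the dual graph is a tree. Let $N$ be the number of slabs of positive depth, and call their cells *clean*.

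Beneath a clean cell of depth $i$ is a *column* of $i$ rows, counting its own. Their labels, read upwards, form its *type* $\sigma$. Its descendants end on a subword $\phi_\sigma(x)$ of a run, called its *base*. Let $W$ be the number of clean cells whose type differs from $\omega$ at its last index only. A member of a slab is *maximal* if it does not lie directly beneath a clean cell.

**Lemma 7.1.** *There is $C_1$, depending only on $\lambda$, such that $C_1(S+N)$ bounds the number of unclean cells, the number of maximal members, and the sum of the word lengths in $\Gamma$ of the runs. Moreover,*
$$\prod_lZ(w_l)\le e^{C_1(S+N)-W}.$$

**Proof.** Let $D$ be the number of unclean cells. A regular unclean cell either has only unclean children or has the end of a slab among its children. So $D\le O(S)+D/\lambda+2N$.

The opposite bank of the top of a maximal member belongs to a light letter or to an unclean cell. So there are at most $S+\lambda D$ maximal members.

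Starting from the runs, successively replace the bottom of each slab by its top and two $t$-edges. This represents the runs by words whose total length is $2N$ plus the number of maximal members.

Finally, each run is the product of the bases of its maximal members. The last bound follows from Lemma 5.1(c), **(T)**, Lemma 5.2 and $Z(e)\le2$. □

### 7.3. Gaps

Choose, in this order, an integer $B\ge2C_1$, the number $\Lambda=4C_1+3$, an integer $m_0\ge1$ with $8\Lambda\lambda^{-m_0}\le1/2$, the number $M=(B+2)\lambda^{m_0}$, and $\beta\ge1$ with $e^{12\Lambda}\lambda^{-\beta}\le1/2$.

All clean cells of a row point in the same direction, which orders its slabs. A *gap* is a pair of consecutive slabs in a row. There are at least $N-S$ gaps.

The *flanks* $c,c'$ of a gap are the last cell of the first slab and the first cell of the second. Let $i,i'$ be their depths, $\sigma,\sigma'$ their types, and $w,w'$ their runs, which are distinct terms of the scheme. Let $d\ge1$ be the number of rows common to their columns. A gap is *exceptional* if one of the following holds.

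1. Between the flanks there are more than $B$ cells, or there is a reverse cell.
2. The type of a flank differs from $\omega$ at an index at least $m_0$ below its depth.
3. $d\le m_0+4(1+i\wedge i'-d)$.
4. The boundary arc from $w$ to $w'$ contains a mark.
5. None of 1–3 holds, and the segment (7.1) below contains a protected edge.

Suppose that none of 1–3 holds. The common rows show that
$$\omega_{i-d+1}\cdots\omega_{i-m_0}=\omega_{i'-d+1}\cdots\omega_{i'-m_0}.$$
By (4.1), $i=i'$. The types agree in their last $d>m_0$ places, and they agree with $\omega$ elsewhere. So $\sigma=\sigma'$.

Let $z$ be the positive word read along the top of the row from $c$ to $c'$ inclusive, starting at $g\in\Gamma$. The bases of the flanks are then the first and last blocks of
$$\text{the segment labelled }\phi_\sigma(z)\text{ starting at }gt_\sigma^{-1}.\tag{7.1}$$
Also $\phi_\sigma(z)=\Phi_{i-m_0}(z')$ with $|z'|\le M$, so this word belongs to $\mathcal U$.

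**Lemma 7.2.** *There are at most $N/2+4\lambda^{-m_0}W+cS$ exceptional gaps.*

**Proof.** *Case 1.* By Lemma 7.1 and the bound on reverse cells, there are at most $(S+N)/2+O(S)$ such gaps.

*Case 2.* A clean cell whose first deviation from $\omega$ lies $l$ levels below its depth has $\lambda^l$ descendants counted by $W$. For fixed $l$ these families are disjoint. So at most $2\lambda^{-m_0}W$ cells have $l\ge m_0$, and each flanks at most two gaps.

*Case 4.* The descendants of different slabs of a row are disjoint. By planarity, the runs of these slabs occur on the boundary in the same cyclic order as the slabs. So the arcs of different gaps in one row are disjoint, and this case occurs at most three times per row.

*Case 5.* The segment (7.1) must lie in $F$, so $t_\sigma$ is the image of $g$ in the free group on $t_0,t_1$. Hence all such gaps in one row have the same $\sigma$. Their segments lie, in order, on one geodesic of $F$, namely the image of the top of the row under $\phi_\sigma$. The protected edges on this geodesic are consecutive, and the bases of flanks contain none. So this case occurs at most once per row.

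*Case 3.* Call the runs and the row tops in a tree $\Omega$ its *lower sides*. For a run $X$ put $D(X)=0$. For the top $X$ of a row, let $D(X)$ be the largest number of rows in a descending path of the dual tree that starts with this row. Let $n_p(\Omega)$ be the number of lower sides with $D(X)\ge p$.

Fix $d$, and let $p\ge0$ be the least integer with $d\le m_0+4(1+p)$. Each $p$ arises from at most $m_0+4$ values of $d$. Consider a gap of Case 3 with this $d$. Let $\rho$ be the lowest common row, and let $\Omega$ be the tree containing its bottom. The two columns continue through different lower sides $X,X'$ of $\Omega$, and $D(X),D(X')\ge p$.

Let $\mathsf e$ be the last edge shared by $X$ and the bottom of $\rho$, in the direction of $X'$. Its far endpoint is either an endpoint of $X$ or a branch point of the hull of the lower sides with $D\ge p$. By $(*)$, there are at most $8n_p(\Omega)$ choices for $\mathsf e$, and $n_p(\Omega)\ge2$.

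The edge $\mathsf e$ determines $\rho$. Two sides meet in a segment, so consecutive common rows are glued along the whole interval between the descendants of $c$ and $c'$. Going up from $\mathsf e$ through $d$ cells therefore leads to a cell between $c$ and $c'$ inclusive. Thus $\mathsf e$ and $d$ determine at most two gaps.

It follows that the number of gaps of Case 3 is at most
$$32(m_0+4)\sum_\Omega\sum_{p\ge0}(n_p(\Omega)-1)_+\le32(m_0+4)\sum_\Omega\sum_{X\ne X_\Omega}(1+D(X)),$$
where $X_\Omega$ is any chosen lower side of $\Omega$.

Root the dual tree. If the row leading from $\Omega$ towards the root has its top in $\Omega$, let $X_\Omega$ be that top. Otherwise let $X_\Omega$ maximize $D$. From a row top $X\ne X_\Omega$, descend by following chosen sides. This gives a path of $D(X)$ rows directed away from the root, and different such paths share no row. So the last double sum is at most $3S$. □

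### 7.4. Summation over schemes

A prefix $v$ of $w_l$ is a *cut* of $\gamma_l$ if $\gamma_l$ is the concatenation of a path in $\mathcal R(v)$ and a path in $\mathcal R(v^{-1}w_l)$. A flank is *uncut* if no cut lies in the interior of its base.

**Lemma 7.3.** *There is $C_2$ such that, for each $S$,*
$$\sum_{\mathbf s\text{ of size }S}e^{N+W/2}\,\mathrm{wt}(\mathbf s)\le e^{C_2S}.$$

**Proof.** *Step 1.* For pieces arising from a pair $(\alpha,\tau)$, every non-exceptional gap has an uncut flank.

Suppose instead that both bases contain cuts. The part of $\alpha$ between these cuts contains no mark and has at most $n$ steps. By (7.1) its displacement lies in $\mathcal U$, so it is a concatenation of atoms. We can therefore merge the two pieces, and everything between them, into one piece. Its segment contains no protected edge. The new choice is allowed and has fewer exposed steps, a contradiction.

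*Step 2.* Let $\kappa_l$ be the largest depth of an uncut flank over $w_l$, or $0$ if there is none.

For each height $h$ form a graph. Its vertices are the rows with top at height $h$, and the runs $w_l$ lying between $1$ and $\kappa_l$ levels below $h$. Its edges are the slabs joining them. This graph is simple. It is planar, because each edge can be drawn down through the descendants of its slab. So it has at most three times as many edges as vertices.

Summing over $h$, we see that at most $6(S+\sum\kappa_l)$ gaps have an uncut flank. Together with Step 1 and Lemma 7.2, this gives
$$N\le c_1S+8\lambda^{-m_0}W+12\sum_l\kappa_l .\tag{7.2}$$

*Step 3.* Now choose the $\gamma_l\in\mathcal R(w_l)$ independently, with probabilities $\pi(\gamma_l)/Z(w_l)$. If a flank of depth $i$ is uncut, then one light atom covers its whole base. By Lemma 5.1(b), this has probability at most $\lambda^{-\beta i}$. There are at most $2N$ flanks, so
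$$\mathbb E\,e^{12\Lambda\sum\kappa_l}\le\prod_l\Big(1+\sum_{\text{flanks over }w_l}(e^{12\Lambda}\lambda^{-\beta})^{i}\Big)\le e^N .$$
Markov's inequality for the event (7.2), together with Lemma 7.1, yields
$$\mathrm{wt}(\mathbf s)\le e^{C_1(S+N)-W}\,e^{\Lambda(c_1S+8\lambda^{-m_0}W-N)+N}\le e^{c_2S-(3C_1+2)N-W/2}.$$

Encode a scheme by its letters $h_l$ and by shortest words in $\Gamma$ for its runs. This uses $15$ symbols. By Lemma 7.1, there are at most $e^{3S+3C_1(S+N)}$ schemes with given $S$ and $N$. Summing over $N$ finishes the proof. □

The last lemma uses the aperiodicity of $\omega$ once more. It shows that a long atom with few exposed steps has very small weight.

**Lemma 7.4.** *There is $k_0$ such that $N+W\ge\lambda^{k/5}$ whenever $k\ge k_0$ and $s\le k/30$.*

**Proof.** Suppose not. For large $k$, Lemma 7.1 then leaves at most $\lambda^{k/4}$ maximal members.

All runs lie at heights in $[-s,s]$. So the affine action gives $\lambda^s\sum|w_l|\ge|u|\ge\lambda^k$. Hence there is a clean cell of depth $i\ge0.7k$. Let $\sigma$ be its type and $h_0$ the height of its run. We have $\sigma_l=\omega_l$ for $l\le k/2$, since otherwise $W\ge\lambda^{k/5}$.

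A row with top at height $h>s$ has both ends on the closing word, so its label is $\omega_h$. Thus $\sigma_l=\omega_{l+h_0}$ whenever $l\le i$ and $l+h_0>s$. It follows that $\omega_l=\omega_{l+h_0}$ for $2s<l\le k/2$. By (4.1), $h_0=0$, and then $\sigma=\omega_1\cdots\omega_i$.

The cell lies in the unique row with top at height $i$. By (5.1), this top is the segment labelled $u_i$ starting at $p_1t_{\omega_1}\cdots p_it_{\omega_i}$. So the base of the cell is a part of $[e,u]$ of length $\lambda^i\ge3$. It therefore contains a protected edge. But it is part of a run, which is a contradiction. □

**Proof of Lemma 5.3.** A light atom $\alpha$ gives $\ell(\alpha)-1\ge\ell(\alpha)/2$ pairs $(\alpha,\tau)$. We have $|u|\le(M+2)\lambda^k$ and $S\le s+3+2\lambda k+M$. So Lemmas 7.3 and 7.4 give
$$\Xi\le\sum_{s\ge1}\varepsilon^s\Big(\sum_{0\le k\le k_0+30s}e^{c(s+k)}+\sum_{k\ge0}e^{c(s+k)}\exp(-\lambda^{k/5}/2)\Big)\le\sum_{s\ge1}(c'\varepsilon)^s .$$
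The constant $c'$ does not depend on $n$, $\theta$ or $\varepsilon$. The right side is at most $\eta/2$ when $\varepsilon\le\varepsilon_0$ and $\varepsilon_0$ is small enough. □
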